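\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\z}{\zeta}
\newcommand{\om}{\omega}
\newcommand{\D}{\mathsf{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\av}[1]{\langle #1\rangle}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\rule{2mm}{2mm}\medskip}
\newenvironment{pfn}{\noindent{\sc Proof}}{\rule{2mm}{2mm}\medskip}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
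\title{Solutions to the nonlinear Schr\"odinger equation\\ concentrating along moving curves and submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent {\sc abstract}. We construct solutions of the time-dependent focusing equation $i\e\pa_t\psi=-\e^2\Delta\psi+V\psi-|\psi|^{p-1}\psi$, on a compact manifold or in $\R^n$, which as $\e\to0$ concentrate along a moving closed submanifold for a time independent of $\e$. The dimension and the codimension are arbitrary, and no symmetry is assumed. The submanifold moves like an elastic membrane carrying a potential flow, and its initial position, density and irrotational velocity can be any real analytic data. The steady states of this law include the weighted minimal submanifolds of Ambrosetti, Malchiodi and Ni, and the curves with momentum of Mahmoudi, Malchiodi and Montenegro. We also prove that the law is necessary for concentration with the ground state profile, and that analyticity cannot in general be weakened to $C^\infty$ regularity. The exponent which is mass-critical in the normal variables is excluded from the existence result.

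\bigskip
\centerline{\bf AMS subject classification: 35Q55, 35B25, 35C08, 35A10, 81Q20}

\section{Introduction}\label{s:i}

This paper concerns the semiclassical limit $\e\to0$ for the equation
\begin{equation}\label{eq:nls}
 i\e\,\pa_t\psi=-\e^2\Delta_g\psi+V(x)\psi-|\psi|^{p-1}\psi\qquad\hbox{on } M .
\end{equation}
Here $(M,g)$ is a compact real analytic manifold without boundary, of dimension $n\ge2$, or the Euclidean space $\R^n$. The potential $V$ is real analytic and bounded with all its derivatives, and $p>1$.

For solutions concentrated at a point, both the statics and the dynamics are understood. Standing waves sit at critical points of $V$ \cite{fw}, and moving solitons obey Newton's law \cite{bj,fgjs}.

For solutions concentrated along a set $K$ of positive dimension, the general results concern statics. Ambrosetti, Malchiodi and Ni \cite{amn} conjectured that real standing waves concentrate along non-degenerate critical points of a weighted volume $\int_KV^\theta$. This was proved, for $\e$ outside a resonant set, for curves in \cite{dkw,mmm,mm}, for hypersurfaces in \cite{wwy} and in general in \cite{msy}; see \cite{dwy} for a recent related result. In \cite{mmm,mm} Mahmoudi, Malchiodi and Montenegro also found complex standing waves with a fast oscillating phase, which transport mass along a curve. These look like steady flows of a mechanical system, and one would like to know whether such a system governs the time-dependent equation. For semilinear wave equations with stable interfaces the corresponding question was answered in \cite{jer,djm}. For \eqref{eq:nls}, the rigorous constructions of moving curved concentration sets that we know of are ring solutions \cite{rap,zw,mrs}, where rotational symmetry removes the tangential variables.

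Without symmetry there is a serious obstacle. The linearization at the normal profile has a negative eigenvalue, which is the source of the resonances in the stationary problem. In the evolution problem it produces the transverse instability of Zakharov and Rubenchik \cite{zr,rt}, with growth rate of order $1/\e$. An error of size $\e^N$ can therefore destroy the profile in a time $O(\e|\log\e|)$, before $K$ has moved appreciably. Our aim is to show that, in spite of this, there are solutions following a geometric law of motion for a time of order one.

\medskip

Let $\Sigma$ be a compact connected analytic manifold without boundary, of dimension $k\in\{1,\dots,n-1\}$, and put $d=n-k$. We always assume that $(d-2)p<d+2$. We let $U$ be the positive radial decaying solution of $-\Delta U+U=U^p$ in $\R^d$, and we set
$$
 \theta=\frac{p+1}{p-1}-\frac d2>0,\qquad C_0=\int_{\R^d}U^2 .
$$
A concentrated state is described by a family of embeddings $X(t,\cdot):\Sigma\to M$, with images $K_t$, and by a positive function $\om(t,\cdot)$ on $\Sigma$, the local frequency. The law of motion is
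\begin{equation}\label{eq:law}
 \frac12D_t\dot X=-\n V+\n^\top\om+\frac{\om}{\theta}\,{\bf H},\qquad\qquad
 \pa_t\big(\om^{\theta-1}d\sigma_t\big)=0 .
\end{equation}
Here $D_t$ is the covariant derivative, while $\n^\top$, ${\bf H}$ and $d\sigma_t$ are the gradient, the mean curvature vector (the trace of the second fundamental form) and the volume element of $K_t$. These are the equations of a membrane whose density is proportional to $\om^{\theta-1}$ and whose tension is proportional to $\om^\theta$.

The tangential part of \eqref{eq:law} gives $\pa_t(\frac12\dot X\cdot dX)=d(\frac14|\dot X|^2-V+\om)$. We call a solution {\em irrotational} if the one-form $\frac12\dot X\cdot dX$ on $\Sigma$ is closed at $t=0$. It then stays closed, with constant periods, and the equations
\begin{equation}\label{eq:S}
 dS=\tfrac12\dot X\cdot dX,\qquad\quad \pa_tS=\tfrac14|\dot X|^2-V+\om
\end{equation}
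define a possibly multivalued function $S$. We say that $\e$ is {\em admissible} if $e^{iS/\e}$ is single-valued. If the periods vanish, every $\e$ is admissible. For $x=\exp_{X(t,s)}y$, with $y$ normal to $K_t$, we define
\begin{equation}\label{eq:prof}
 \Psi^0_\e(t,x)=\chi_0(|y|)\,\om^{\frac1{p-1}}\,U\Big(\frac{\sqrt\om\,|y|}{\e}\Big)\,e^{i\Theta(t,x)/\e},
 \qquad \Theta=S+\tfrac12\dot X\cdot y ,
\end{equation}
where $\chi_0$ is a fixed cutoff function with small support, equal to $1$ near $0$. Errors are measured in the norm
$$
 \|\phi\|_\e=\e^{-\frac d2}\big(\|\phi\|_{L^2}+\e\|\n\phi\|_{L^2}\big)+\e^{-\frac d{p+1}}\|\phi\|_{L^{p+1}},
$$
in which $\Psi^0_\e$ has size of order one. In order to have a Cauchy theory for \eqref{eq:nls}, and for no other purpose, we assume one of the following conditions, where $m=[n/2]+1$:
\begin{equation}\label{eq:H}
 \hbox{(i) } n\le3;\qquad \hbox{(ii) $p$ is an odd integer or } p>m;\qquad
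 \hbox{(iii) } M=\R^n,\ (n-2)p<n+2 .
\end{equation}
Our main result is the following.

\begin{thm}\label{t:main}
Assume \eqref{eq:H} and $p\ne1+\frac4d$. Let $(X,\om)$ be a real analytic irrotational solution of \eqref{eq:law}, defined for $t$ near $0$. Then there exist $T,C,\e_0>0$ such that for every admissible $\e<\e_0$ equation \eqref{eq:nls} has a solution $\psi_\e$ on $[-T,T]$ with
$$
 \sup_{|t|\le T}\|\psi_\e(t)-\Psi^0_\e(t)\|_\e\le C\e .
$$
In cases {\rm (i)} and {\rm (ii)} one also has $|\psi_\e-\Psi_\e^0|\le C\e$ pointwise. The constants are uniform if $(X,\om)$ depends analytically on a parameter in a compact subset of a Euclidean space.
\end{thm}

\noindent No non-degeneracy, smallness of the momentum or gap condition is required. The admissibility of $\e$ can also be dispensed with, and the initial shape is arbitrary.

\begin{cor}\label{c:cauchy}
Assume \eqref{eq:H} and $p\ne1+\frac4d$. Prescribe at $t=0$ an analytic embedding $X$, a positive analytic function $\om$ and an analytic velocity $\dot X$ such that $\dot X\cdot dX$ is closed. Then for some $T>0$ system \eqref{eq:law} has a unique analytic solution on $[-T,T]$. Moreover, for every small $\e$ there is a solution $\psi_\e$ of \eqref{eq:nls} on $[-T,T]$ such that, as measures and for each $t$,
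$$
 \e^{-d}|\psi_\e|^2\rightharpoonup C_0\,\om^{\theta-1}d\sigma_t,\qquad\quad
 \e^{1-d}\,\Im(\overline\psi_\e\n\psi_\e)\rightharpoonup \tfrac12C_0\,\dot X\,\om^{\theta-1}d\sigma_t
 \qquad\hbox{as }\e\to0 .
$$
\end{cor}

\noindent The converse holds for smooth data and for every exponent.

\begin{thm}\label{t:conv}
Let $(K_t)_{t\in[0,T]}$ be a smooth family of closed $k$-dimensional submanifolds, let $\om$ be a smooth positive function on it, and let $\Theta$ be any smooth, possibly multivalued, phase defined near it. Define $\Psi^0_\e$ by the first formula in \eqref{eq:prof}. Suppose that, along a sequence $\e\to0$, there are solutions $\psi_\e$ of \eqref{eq:nls} with $\sup_{[0,T]}\|\psi_\e-\Psi^0_\e\|_\e\to0$. Then the flow $X$ of $2\n\Theta$ carries $K_0$ to $K_t$, and $(X,\om)$ solves \eqref{eq:law}.
\end{thm}

\noindent For $p<1+\frac4d$, that is $\theta>1$, the longitudinal part of \eqref{eq:law} is elliptic in space-time. As a consequence, the regularity assumption in Corollary \ref{c:cauchy} is not an artifact of the proof.

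\begin{cor}\label{c:sharp}
Let $M$ be a flat torus, $V=0$, $k=1$ and $p<1+\frac4{n-1}$. Suppose that the assumptions of Theorem \ref{t:conv} hold for some $T>0$, that $K_0$ is a closed geodesic, and that $\n\Theta=0$ on $K_0$ at $t=0$. Then $\om(0,\cdot)$ is real analytic.
\end{cor}

\noindent Some special solutions of \eqref{eq:law} are worth recording.

\smallskip\noindent
(a) For a membrane at rest with $\om=V$ one gets $\theta\,\n^\perp V=V{\bf H}$, the Euler equation of $\int_KV^\theta$. For a steady flow along a fixed curve, with phase $-f$ and $\om=V+f'^2$, one gets
$$
 f'=\hbox{const}\cdot\om^{1-\theta},\qquad\quad \n^\perp V=\Big(\frac\om\theta-2f'^2\Big){\bf H}.
$$
These are the conditions of \cite{mmm,mm}, where the letter $\theta$ denotes $p-1$ times our exponent.

\smallskip\noindent
(b) For $V=0$ in $\R^n$, $d=1$ and $p<5$, there are spheres of radius $r(t)$ with $\dot r^2=4\frac{5-p}{p+3}\om$ and $r^{n-1}\om^{\theta-1}$ constant. This is the law of the collapsing rings of \cite{fgw,mrs}.

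\smallskip\noindent
(c) For $V=0$ and $\om$ constant, every closed curve sliding along itself with speed $\sqrt{2\om/\theta}$ is a solution. Thus, for $p\neq3$, a filament in $\R^3$ can keep the shape of any analytic knot for a time independent of $\e$.

\medskip

The limits of Theorem \ref{t:main} should be stated as well. The time $T$ is in general small. The initial datum is a carefully prepared $O(\e)$ correction of $\Psi^0_\e(0)$. Finally, the case $\theta=1$ remains open. It includes cubic filaments in $\R^3$, for which \eqref{eq:law} is the equation of an inextensible string, with $\om$ as a Lagrange multiplier. The cubic equation is covered for curves in dimension two and for surfaces in dimension three.

\medskip

We now describe the proof. To beat the instability we construct approximate solutions with an error $e^{-c/\e}$, and then use Gronwall's inequality. This principle goes back to G\'erard's work \cite{ger} on analytic WKB solutions which do not concentrate; see also \cite{tho}. Here the expansion couples an elliptic problem in each normal fibre with an evolution problem for the position and the phase, and its $j$-th term has to be bounded by $C^jj^j$. Two difficulties appear.

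The first one is that the nonlinearity is not analytic at $\psi=0$, while the solution is exponentially small on most of the relevant region. Moreover, corrections of the usual additive form become larger than $U$ at normal distance of order $\e^{-1/2}$, in stretched variables, whereas we must reach distances of order $\e^{-1}$. We therefore expand $\log\psi$. This requires an inverse of the linearized operators which loses nothing on gradients, in weights depending on $j$. We obtain it in Lemma \ref{l:inv}, by combining a barrier with Bernstein's inequality on spheres.

The second one is that the solvability conditions in the fibres have to be divided by $\e$, which may cost derivatives. In the spirit of Whitham's method \cite{whi}, we replace them by the averaged conservation laws of mass and normal momentum. These have Cauchy--Kowalevski form exactly when $\theta\ne1$. The whole expansion then follows from a single contraction in a Banach algebra of formal series. The norms are adapted from those of Boutet de Monvel and Kr\'ee \cite{bk} and from Nagumo's, see \cite{wal}. The use of a normal shift and of a phase correction as unknowns is taken from \cite{dkw,mmm,mm}. For flat solitons, the formal description of long waves by a gas of negative compressibility is classical, see \cite{tz}.

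Section \ref{s:red} contains the equations in the normal bundle and the functional setting. The approximate solutions are built in Section \ref{s:as}. Theorem \ref{t:main} and Corollary \ref{c:cauchy} are proved in Section \ref{s:pf}, and the two converse statements in Section \ref{s:conv}.

\begin{center}
{\bf Notation and conventions}
\end{center}

\noindent The index $l$ labels tangential coordinates, $a,b,c$ label normal ones, and $\mu,\nu$ label both. Repeated indices are summed. A star stands for one of the variables $t,s^1,\dots,s^k$. If $F$ is a formal series in $\e$, then $F_j$ is the coefficient of $\e^j$. In Sections \ref{s:red} and \ref{s:as}, when applied to functions of $\z\in\R^d$, the symbols $\n$ and $\Delta$ refer to $\z$, and $r=|\z|$. Solutions of \eqref{eq:nls} are strong, meaning that each term of the equation is in $L^\infty_tL^2_x$.

We use the following known properties of $U$, see \cite{gnn,wei,kwo}. For $r\ge1$ the function $U$ is comparable to $r^{-\frac{d-1}2}e^{-r}$, and $U'/U\to-1$. By interior estimates, $\n\log U$ is then bounded with all its derivatives. The operators $-\Delta+1-U^{p-1}$ and $-\Delta+1-pU^{p-1}$ are Fredholm from $H^2$ to $L^2$, with kernels spanned by $U$ and by $\pa_1U,\dots,\pa_dU$ respectively. Finally, by the Pohozaev identities,
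\begin{equation}\label{eq:poh}
 \int\Big(|\n U|^2+U^2-\frac2{p+1}U^{p+1}\Big)=\frac2d\int|\n U|^2=\frac{p-1}{p+1}\int U^{p+1}=\frac{C_0}\theta .
\end{equation}

\section{Reduction of the problem to the normal bundle}\label{s:red}

In Sections \ref{s:red}--\ref{s:pf} the pair $(X,\om)$ is as in Theorem \ref{t:main}. Note that $p\neq1+\frac4d$ means $\theta\ne1$.

\subsection{Moving Fermi coordinates}

With $\Theta$ as in \eqref{eq:prof}, define near $K_t$ the effective potential
$$
 \Omega=\pa_t\Theta+|\n\Theta|^2+V ,
$$
where the time derivative is taken at a fixed point of $M$. Choose analytic coordinates $s$ centred at a point of $\Sigma$, and a local analytic orthonormal frame $E_a(t,s)$ of the normal bundle of $K_t$. We use the coordinates $(s,y)\mapsto\exp_{X(t,s)}(y^aE_a)$. In these coordinates the operator $\pa_t+2\n\Theta\cdot\n$ takes the form $\pa_t+v^\mu\pa_\mu$, where from now on $\pa_t$ is the coordinate derivative. We put $J=\sqrt{\det g_{\mu\nu}}$ and $\Gamma^\nu=J^{-1}\pa_\mu(Jg^{\mu\nu})$. Liouville's formula for the flow of $2\n\Theta$ reads
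\begin{equation}\label{eq:liou}
 \pa_tJ+\pa_\mu(Jv^\mu)=2J\Delta_g\Theta .
\end{equation}
We call $g^{\mu\nu},J^{\pm1},\Gamma^\nu,v^\mu,\Omega,\Delta_g\Theta$ and their first derivatives the {\em coefficients}. For some $r_0\in(0,1]$ they extend to bounded holomorphic functions on $\{|t|,|s|,|y|<r_0\}$. We may assume the same for $\log\om$ and its first derivatives.

\begin{lem}\label{l:geo}
On $\{y=0\}$ one has
$$
 g^{ab}=\delta^{ab},\quad g^{la}=0,\quad \pa_cg^{ab}=0,\quad \pa_a\log J=-H_a,\quad
 v=0,\quad \Omega=\om,\quad \pa_a\Omega=\frac\om\theta H_a ,
$$
and $\fm:=J\om^{\theta-1}|_{y=0}$ does not depend on $t$.
\end{lem}

\begin{pf}
The first four formulas are standard for Fermi coordinates. By \eqref{eq:S} and \eqref{eq:prof} we have $\n\Theta(t,X)=\frac12\dot X$, which means that $v=0$. Differentiating $\Theta(t,X)=S$ in time and using \eqref{eq:S} we get $\Omega=\om$. Differentiating $\n\Theta(t,X)=\frac12\dot X$ we get $\n\Omega=\frac12D_t\dot X+\n V$ on $K_t$. The remaining assertions are then contained in \eqref{eq:law}.
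\end{pf}

\subsection{The equations in logarithmic form}

Let $\lambda=\om^{-1/2}$. We look for $\psi$ in the form
\begin{equation}\label{eq:ans}
 \psi=\exp\Big(A+\frac i\e(\Theta+B)\Big),\qquad
 A=\frac{\log\om}{p-1}+\log U(\z)+\alpha,\qquad B=\varphi+\e\beta,\qquad y=Y+\e\lambda\z .
\end{equation}
The unknowns are real: $\varphi$ and $Y=(Y^a)$ depend on $(t,s)$, while $\alpha$ and $\beta$ depend on $(t,s,\z)$. In the variables $(t,s,\z)$, the coordinate derivatives of the system $(t,s,y)$, multiplied by $\e$, become
$$
 \D_a=\lambda^{-1}\pa_{\z^a},\qquad\quad
 \D_*=\e\pa_*-\lambda^{-1}\big(\pa_*Y+\e\,\pa_*\lambda\,\z\big)\cdot\n .
$$
The derivatives of $\e A$ and of $B$ in the system $(t,s,y)$ are therefore
$$
 P_a=\D_aA,\qquad P_*=\D_*A,\qquad Q_a=\D_a\beta,\qquad Q_*=\pa_*\varphi+\D_*\beta .
$$
A direct computation gives
\begin{equation}\label{eq:res}
 \cS_\e(\psi):=i\e\pa_t\psi+\e^2\Delta_g\psi-V\psi+|\psi|^{p-1}\psi=(i\cR_i-\cR_r)\,\psi ,
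\end{equation}
where in $\cS_\e$ the time derivative is the one in \eqref{eq:nls}, and
\begin{align*}
 \cR_i&=P_t+v^\mu P_\mu+g^{\mu\nu}(2P_\mu Q_\nu+\D_\mu Q_\nu)+\e\Gamma^\nu Q_\nu+\e\Delta_g\Theta,\\
 \cR_r&=Q_t+v^\mu Q_\mu+g^{\mu\nu}(Q_\mu Q_\nu-P_\mu P_\nu-\D_\mu P_\nu)-\e\Gamma^\nu P_\nu+\Omega-e^{(p-1)A}.
\end{align*}
The coefficients are evaluated at $y=Y+\e\lambda\z$.

No negative power of $\e$ occurs in $\cR_i$ and $\cR_r$. Expanding the coefficients and the exponential in Taylor series, we can therefore evaluate them on formal series in $\e$. We call $(\alpha,\beta,\varphi,Y)$ a {\em regular series} if it has no constant term, if each $\varphi_j,Y_j$ is analytic, and if each $\alpha_j,\beta_j$ is smooth, with all derivatives growing at most polynomially in $\z$.

\subsection{The averaged conservation laws}

We define the average over a fibre as
$$
 \av F=\lambda^d\int_{\R^d}Je^{2A}F\,d\z .
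$$
We also set
$$
 \cE=Q_t+v^\mu Q_\mu+g^{\mu\nu}(Q_\mu Q_\nu+P_\mu P_\nu)+\Omega-\tfrac2{p+1}e^{(p-1)A},
$$
$$
 \cF^\mu=v^\mu+2g^{\mu\nu}Q_\nu,\qquad \cF^\mu_a=\cF^\mu Q_a+2g^{\mu\nu}P_\nu P_a,\qquad
 \mathcal N_a=J^{-1}\pa'_a(J\cE),
$$
where $\pa'_a$ differentiates in $y^a$ the coefficients only.

\begin{lem}\label{l:cons}
For every regular series one has
\begin{align}
 \e\big(\pa_t\av1+\pa_l\av{\cF^l}\big)&=2\av{\cR_i},\label{eq:mass}\\
 \e\big(\pa_t\av{Q_a}+\pa_l\av{\cF^l_a}+\av{\mathcal N_a}\big)&=2\av{\cR_iQ_a-\cR_rP_a}.\label{eq:mom}
\end{align}
The constant term of $\av1$ is $C_0\fm$. The series $\cR_i$, $\cR_r$, $\av{Q_a}$, $\av{\cF^l}$, $\av{\cF^l_a}$, $\av{\mathcal N_a}$ have no constant term.
\end{lem}

\begin{pf}
Let first $A,B$ be smooth functions of $(t,s,y)$, and consider the Lagrangian $\mathfrak l=Je^{2A}\cE$. Using \eqref{eq:liou}, its Euler--Lagrange expressions are found to be
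\begin{equation}\label{eq:EL}
 \pa_t(Je^{2A})+\pa_\mu(Je^{2A}\cF^\mu)=\frac2\e Je^{2A}\cR_i,\qquad
 \frac{\pa\mathfrak l}{\pa A}-\pa_\mu\frac{\pa\mathfrak l}{\pa(\pa_\mu A)}=2Je^{2A}\cR_r .
\end{equation}
By the chain rule and \eqref{eq:EL},
$$
 \pa_a\mathfrak l=Je^{2A}\Big[\mathcal N_a+\frac2\e(\cR_rP_a-\cR_iQ_a)\Big]
 +\pa_t(Je^{2A}Q_a)+\pa_\mu(Je^{2A}\cF^\mu_a).
$$
After multiplication by $\e$, this identity and the first one in \eqref{eq:EL} involve only the derivations $\D$, so they hold order by order for regular series. For $F$ decaying exponentially in $\z$, an integration by parts gives $\int\D_aF\,d\z=0$ and $\lambda^d\int\D_*F\,d\z=\e\pa_*(\lambda^d\int F\,d\z)$. This proves \eqref{eq:mass} and \eqref{eq:mom}.

At order zero we have $y=0$, $Q=0$, $P_*=0$ and $P_a=\sqrt\om\,\pa_a\log U$. By Lemma \ref{l:geo} and the equation of $U$, all the assertions on the constant terms are then immediate, except for the last one. By \eqref{eq:poh}, the constant term of $\av{\mathcal N_a}$ is $C_0\fm\,(\pa_a\Omega-\om H_a/\theta)$, which vanishes by Lemma \ref{l:geo}.
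\end{pf}

\subsection{Spaces of formal series}

For $h\in\mathbb N$ let $[F]_{h,\z}$ be the norm of $F$ in $C^{h,1/2}(B_1(\z))$, normalized so that it is submultiplicative and $[1]_{h,\z}=1$. We use the weights
$$
 w_0=1,\qquad w_j(\z)=(2j+r)^j,\qquad \tilde w_j(\z)=\frac{(2j+r)^{j+1}}{j+1}\qquad(j\ge1).
$$
They satisfy
\begin{equation}\label{eq:w}
 w_jw_{j'}\le w_{j+j'},\qquad (2j+2+r)\,w_j\le w_{j+1},\qquad w_j(\z')\le e^{|\z-\z'|/2}w_j(\z),
\end{equation}
and $w_j\le\tilde w_j\le(2+r)w_j$. Given $\eta\in(0,1]$, we consider the complex domain
$$
 D_\eta=\big\{(t,s)\in\C\times\C^k\ :\ \delta(t,s):=r_0-|s|-|t|/\eta>0\big\}.
$$
Let $\cA^h$ be the space of formal series $F=\sum_{j\ge0}\e^jF_j(t,s,\z)$, with $F_j$ holomorphic in $(t,s)\in D_\eta$, such that
$$
 \|F\|_h=\sum_{j\ge0}\eta^{2j}\sup_{t,s,\z}\frac{\delta^j\,[F_j]_{h,\z}}{w_j(\z)}<\infty .
$$
We denote by $\cA_\flat$ the subspace of series which are independent of $\z$ and have no constant term. Recalling that $m=[n/2]+1$, we let $\cX$ be the space of series without constant term such that
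$$
 \|\alpha\|_\cX=\sum_{j\ge1}\eta^{2j}\sup_{t,s,\z}\delta^j\Big(\frac{[\n\alpha_j]_{m+1,\z}}{w_j(\z)}+\frac{[\alpha_j]_{m+1,\z}}{\tilde w_j(\z)}\Big)<\infty .
$$
These are Banach spaces. Finally we set $IF=\int_0^tF\,dt'$.

\begin{lem}\label{l:alg}
The following properties hold for $h\in\{m,m+1\}$, with constants independent of $\eta$.
\begin{description}
\item[a] $\cA^h$ is a Banach algebra, and $\n$ is bounded from $\cA^{m+1}$ to $\cA^m$.
\item[b] The operators $\e$, $\e\z^a$, $\e\pa_*$ and $I$ have norm at most $C\eta$ on $\cA^h$. The operator $I\pa_l$ has norm at most $C\eta$ on $\cA_\flat$.
\item[c] For $\alpha\in\cX$ one has $\|\n\alpha\|_{m+1}\le C\|\alpha\|_\cX$ and $\|\e\pa_*\alpha\|_{m+1}\le C\eta\|\alpha\|_\cX$.
\item[d] For some $\varrho_0>0$, the maps $\alpha\mapsto U^{p-1}e^{(p-1)\alpha}$ and $\alpha\mapsto Ue^{2\alpha}$ are holomorphic and bounded from $\{\|\alpha\|_\cX\le\varrho_0\}$ into $\cA^m$.
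\item[e] The map $F\mapsto\int UF\,d\z$ is bounded on $\cA^m$.
\end{description}
\end{lem}

\begin{pf}
Property {\bf a} follows from the first inequality in \eqref{eq:w}, and {\bf e} from the third one with $\z=0$.

If a holomorphic function satisfies $|f|\le\delta^{-j}$ in $D_\eta$, then Cauchy's estimate on discs of radius $\delta/(j+1)$ in $s$, and $\eta\delta/(j+1)$ in $t$, gives
$$
 |\pa_lf|+\eta|\pa_tf|\le C(j+1)\,\delta^{-j-1}.
$$
Multiplication by $\e$ raises the order by one, which brings a factor $\eta^2$ in the norm. Since $\delta\le1$ and $(j+1+r)w_j\le w_{j+1}$, we get the bounds for $\e$, $\e\z^a$ and $\e\pa_*$. Since $(j+1)\tilde w_j\le w_{j+1}$, we also get {\bf c}. On the segment from $0$ to $t$, which has length at most $\eta$, the function $\delta$ is decreasing. This gives the bound for $I$. For $j\ge1$ the integral of $\delta^{-j-1}$ on this segment is at most $\eta\,\delta(t,s)^{-j}/j$, which gives the bound for $I\pa_l$.

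To prove {\bf d}, let $\varpi=\sqrt{1+r^2}$. Then $\|\alpha/\varpi\|_m\le C\|\alpha\|_\cX$. Moreover, for fixed $\tau>0$, the exponential decay of $U$ gives $\|U^\tau\varpi^q\|_m\le C^{q+1}q!$ for all $q\in\mathbb N$. Hence, for fixed $\kappa$, the series
$$
 U^\tau e^{\kappa\alpha}=\sum_{q\ge0}\frac{\kappa^q}{q!}\,(U^\tau\varpi^q)\,(\alpha/\varpi)^q
$$
converges normally when $\|\alpha\|_\cX$ is small.
\end{pf}

\subsection{Invertibility in weighted spaces}

Conjugating the two linearized operators by $U$ we obtain
$$
 \cL_i=-\Delta-2\n\log U\cdot\n,\qquad\quad \cL_r=\cL_i-(p-1)U^{p-1}.
$$
In $L^2(U^2d\z)$, the kernel of $\cL_i$ consists of the constants, and that of $\cL_r$ is spanned by the functions $\pa_a\log U$. We will need the identities
\begin{equation}\label{eq:id}
 \cL_i\z^a=-2\pa_a\log U,\qquad \cL_rZ=-1,\qquad 2\int U^2Z=(\theta-1)C_0,
\end{equation}
where $Z=\frac1{p-1}+\frac12\z\cdot\n\log U$. The last two follow by differentiating $\om^{\frac1{p-1}}U(\sqrt\om\,\z)$, and its mass, at $\om=1$.

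We say that a function of $\z$ has {\em degree} at most $q$ if, on each sphere centred at the origin, it is a sum of spherical harmonics of degree at most $q$. For $d=1$ and $q\geq1$ this is no restriction. Degrees add under the operations $FG$ and $\n F\cdot\n G$. They are not increased by $\Delta$, and they increase by at most one under $\z^a$ and $\pa_a$.

\begin{lem}\label{l:inv}
Let $\cL$ be $\cL_i$ or $\cL_r$, and let $j\ge1$. Let $f$ have degree at most $3j$ and satisfy $[f]_{m,\z}\le w_j(\z)$ for all $\z$. Then there is a unique pair $(u,\kappa)$, with $\kappa\in\ker\cL$, $Uu\in H^2$ and $u\perp\ker\cL$ in $L^2(U^2d\z)$, such that $\cL u=f+\kappa$. The function $u$ has degree at most $3j$, and
$$
 \sup|\kappa|\le Cw_j(0),\qquad [u]_{m+1,\z}\le C\tilde w_j(\z),\qquad [\n u]_{m+1,\z}\le Cw_j(\z),
$$
where $C$ is independent of $j$.
\end{lem}

\begin{pf}
We may take $f$ real. By \eqref{eq:w} we have $\|Uf\|_{L^2}\le Cw_j(0)$. The Fredholm alternative gives existence, uniqueness, the bound on $\kappa$, and $\|Uu\|_{L^2}\le Cw_j(0)$. Since $\cL$ commutes with rotations, $u$ has degree at most $3j$.

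\smallskip\noindent{\bf Step 1: the bound on $u$.} As functions of $r$, the weights satisfy $\tilde w_j'=w_j$ and $\tilde w_j''\le\frac12w_j$. Therefore
$$
 \cL\tilde w_j\ge\Big(-\frac12-\frac{d-1}r-2\frac{U'}U-(p-1)(2+r)U^{p-1}\Big)w_j\ge w_j\qquad\hbox{for } r\ge R,
$$
where $R$ is independent of $j$. We also take $R$ so large that $pU^{p-1}<1$ for $r\ge R$. In $B_R$, interior estimates give $|u|\le Cw_j(0)$. Outside $B_R$ we can compare $\pm Uu$ with $CU\tilde w_j$ by the maximum principle in $H^1$. Hence $|u|\le C\tilde w_j$ everywhere. The weights are comparable, uniformly in $j$, on balls of radius two, so Schauder estimates give
\begin{equation}\label{eq:rough}
 [u]_{m+2,\z}\le C\tilde w_j(\z).
\end{equation}
Since $U^{p-1}\tilde w_j\le Cw_j$, it follows that $\cL_iu=\tilde f$ with $[\tilde f]_{m,\z}\le Cw_j(\z)$.

\smallskip\noindent{\bf Step 2: the bound on $\n u$.} For $r\le j$ we have $\tilde w_j\le3w_j$, so \eqref{eq:rough} gives $|\n u|\le Cw_j$. Let now $r\ge j$, and denote by $\vartheta$ the angular variable. On each great circle $u$ is a trigonometric polynomial of degree at most $3j$. By Bernstein's inequality,
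$$
 r^{-1}|\n_\vartheta u|+r^{-2}|\Delta_\vartheta u|\le C\Big(\frac jr+\frac{j^2}{r^2}\Big)\tilde w_j\le Cw_j .
$$
The equation $\cL_iu=\tilde f$ then gives $|\pa_r(r^{d-1}U^2\pa_ru)|\le Cr^{d-1}U^2w_j$. By \eqref{eq:rough}, $r^{d-1}U^2\pa_ru$ tends to zero at infinity. Since $r^{d-1}U^2$ is comparable to $e^{-2r}$, using \eqref{eq:w} we find
$$
 |\pa_ru|\le C\int_r^\infty e^{-2(r'-r)}w_j(r')\,dr'\le Cw_j(r).
$$
Thus $|\n u|\le Cw_j$ everywhere. Finally, $\cL_i$ annihilates constants. We can therefore apply the Schauder estimates to $u-u(\z)$ in $B_2(\z)$, and we obtain the bound on $[\n u]_{m+1,\z}$.
\end{pf}

\section{Approximate solutions}\label{s:as}

We first solve the equations to all orders in $\e$, with bounds on the coefficients, and then we truncate the series. To make the solution unique we impose the orthogonality conditions
\begin{equation}\label{eq:N1}
 \int U^2\beta\,d\z=0,\qquad\quad \int U\n U\,\alpha\,d\z=0,
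\end{equation}
and the initial conditions
\begin{equation}\label{eq:N2}
 \varphi=0,\qquad Y=0,\qquad \av1=C_0\fm,\qquad \av{Q_a}=0\qquad\quad\hbox{at } t=0 .
\end{equation}
We regard $Y$ and $\z$ as normal vectors. Then \eqref{eq:N1}, \eqref{eq:N2} and the equations $\cR_i=\cR_r=0$ do not depend on the choice of the chart and of the frame.

\begin{pro}\label{p:formal}
There exist $T_1,C_1>0$ and a regular series, defined for $|t|\le T_1$ over the whole of $\Sigma$, which satisfies $\cR_i=\cR_r=0$, \eqref{eq:N1} and \eqref{eq:N2}. One has $\varphi_1=0$ and $Y_1=0$. Moreover, in each chart of a finite atlas, for all $j\ge1$ and all derivatives $\pa^\gamma$ in $(t,s)$ of order at most $m+2$,
\begin{equation}\label{eq:gev}
 |\pa^\gamma\varphi_j|+|\pa^\gamma Y_j|\le C_1^jj^j,\qquad\quad
 [\pa^\gamma\n\alpha_j]_{m+1,\z}+\frac{|\pa^\gamma\alpha_j|}{1+r}\le C_1^j(j+r)^j ,
\end{equation}
and $\beta_j$ satisfies the same estimate as $\alpha_j$.
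\end{pro}

\subsection{The contraction argument}\label{ss:contr}

We work in one chart. We take as unknowns $\dot\varphi$ and $\dot Y$, with $\varphi=I\dot\varphi$ and $Y=I\dot Y$, and we add Lagrange multipliers $c$ and ${\bf c}=(c^a)$. Let $\mathcal U$ be the space of
$$
 u=(\alpha,\beta,\dot\varphi,\dot Y,c,{\bf c})\in\cX^2\times\cA_\flat^{2+2d}
$$
which satisfy \eqref{eq:N1} and for which $\alpha_j,\beta_j$ have degree at most $3j$. Let $\mathcal V$ be the space of $(f_i,f_r,G,G_a)\in(\cA^m)^2\times\cA_\flat^{1+d}$ such that $f_i,f_r$ have no constant term, and their $j$-th coefficients have degree at most $3j$. We consider the integrated conservation laws
$$
 \cG=\av1-C_0\fm+I\pa_l\av{\cF^l},\qquad\quad
 \cG_a=\av{Q_a}+I\pa_l\av{\cF^l_a}+I\av{\mathcal N_a},
$$
and the map
$$
 \cT(u)=\big(\cR_i-c,\ \ \cR_r-{\bf c}\cdot\n\log U,\ \ \cG,\ \ \cG_a\big).
$$
All the constants below are independent of $\eta$.

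\medskip\noindent{\bf Step 1: structure of $\cT$.} Let $\|u\|\le\varrho_0$, and let $\eta$ be small. By Lemma \ref{l:alg} {\bf b}, the series $Y$, $\pa_lY$, $\pa_l\varphi$ and $y=Y+\e\lambda\z$ have norm $O(\eta)$. So each coefficient, evaluated at $y$, is a convergent series in $\cA^{m+1}$, and it differs by $O(\eta)$ from its value at $y=0$. By Lemma \ref{l:alg} {\bf c}, all the $P$'s and $Q$'s are bounded in $\cA^{m+1}$, and $P_l,Q_l=O(\eta)$. The operators $\D_\mu$ are bounded from $\cA^{m+1}$ to $\cA^m$, and $\D_l$ has norm $O(\eta)$. The exponentials and the averages are controlled by Lemma \ref{l:alg} {\bf d} and {\bf e}. By the last part of Lemma \ref{l:cons}, the components of $\cT$ have no constant term, and $I\pa_l$ acts only on elements of $\cA_\flat$.

It follows that $\cT$ is holomorphic and bounded on the ball of radius $\varrho_0$, and that
\begin{equation}\label{eq:TT0}
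 \|\cT(u)-\cT^\circ(u)\|\le C\eta .
\end{equation}
Here $\cT^\circ$ is obtained by dropping every term which contains one of the operators in Lemma \ref{l:alg} {\bf b}. By Lemma \ref{l:geo}, it is given by the same formula as $\cT$, with
\begin{align*}
 \cR_i^\circ&=-\sqrt\om\,\dot Y\cdot\n(\log U+\alpha)+\om\big[2\n\alpha\cdot\n\beta-\cL_i\beta\big],\\
 \cR_r^\circ&=\dot\varphi-\sqrt\om\,\dot Y\cdot\n\beta+\om\big[\cL_i\alpha-U^{p-1}(e^{(p-1)\alpha}-1)+|\n\beta|^2-|\n\alpha|^2\big],\\
 \cG^\circ&=\fm\int U^2(e^{2\alpha}-1),\qquad\qquad \cG^\circ_a=\fm\sqrt\om\int U^2e^{2\alpha}\pa_a\beta .
\end{align*}

We still have to check the condition on the degrees. After expansion, each term of $\cR_i$ and $\cR_r$ contains at most two derivatives in $\z$. Apart from these, it is a product of functions of $(t,s)$, of radial functions, of $\alpha,\beta$ and their $(t,s)$-derivatives, and of two further kinds of factors: $\e\z^a$, and elements of $\cA_\flat$, including $\e$ itself. A factor of one of these two kinds has, at order $j$, degree at most $3j-2$. If one of them is present, it compensates for the two derivatives. If none is present, the term belongs to $\cR_i^\circ$ or $\cR_r^\circ$ with $\dot\varphi=\dot Y=0$, and these involve derivatives only through $\Delta$ and $\n F\cdot\n G$. Hence $\cT$ and $\cT^\circ$ take values in $\mathcal V$.

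\medskip\noindent{\bf Step 2: the linear part.} We have $\cT^\circ(0)=0$. If $\mathbb L=d\cT^\circ(0)$, the equation $\mathbb Lu=(f_i,f_r,G,G_a)$ reads
\begin{equation}\label{eq:lin}
 \begin{array}{ll}
 -\om\cL_i\beta-\sqrt\om\,\dot Y\cdot\n\log U-c=f_i,\qquad & \om\cL_r\alpha+\dot\varphi-{\bf c}\cdot\n\log U=f_r,\\[2mm]
 \fm\sqrt\om\int U^2\pa_a\beta=G_a, & 2\fm\int U^2\alpha=G .
 \end{array}
\end{equation}
By \eqref{eq:id}, the first line is equivalent to
$$
 \beta=\frac{\dot Y\cdot\z}{2\sqrt\om}+\tilde\beta,\qquad\quad \alpha=\frac{\dot\varphi}{\om}Z+\tilde\alpha ,
$$
where $\tilde\alpha,\tilde\beta,c,{\bf c}$ solve the same equations with $\dot\varphi=\dot Y=0$. Lemma \ref{l:inv}, applied to each coefficient, determines these four unknowns and bounds their norms by $C(\|f_i\|_m+\|f_r\|_m)$. The second line of \eqref{eq:lin} becomes
$$
 \frac{\fm C_0}2\,\dot Y^a=G_a-\fm\sqrt\om\int U^2\pa_a\tilde\beta,\qquad\quad
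 \frac{(\theta-1)\fm C_0}{\om}\,\dot\varphi=G-2\fm\int U^2\tilde\alpha .
$$
Since $\theta\ne1$, it determines $\dot Y$ and $\dot\varphi$, with bounded norms. Lemma \ref{l:inv} also bounds $\dot Y\cdot\z$ and $\dot\varphi Z$ in $\cX$. Therefore $\mathbb L:\mathcal U\to\mathcal V$ is an isomorphism and $\|\mathbb L^{-1}\|\le C$.

\medskip\noindent{\bf Step 3: the fixed point.} By \eqref{eq:TT0} and Cauchy's estimates for holomorphic maps, we have $\|\cT(0)\|\le C\eta$, and $\|d\cT(u)-\mathbb L\|\le C(\varrho+\eta)$ for $\|u\|\le\varrho\le\varrho_0/2$. We fix first $\varrho$ and then $\eta$ small. The map $u\mapsto u-\mathbb L^{-1}\cT(u)$ is then a contraction of the ball of radius $\varrho$. Its fixed point satisfies $\cT(u)=0$, and it is real for real $(t,s)$.

The fixed point is a regular series. Indeed, at order $j$ the first two equations express $\cL_i\beta_j$ and $\cL_r\alpha_j$ through lower order coefficients and through $\varphi_j,Y_j,c_j,{\bf c}_j$, so one can use interior estimates inductively. On the set $\{|t|\le\eta r_0/8,\ |s|\le r_0/8\}$, the definition of the norms and Cauchy's estimates give \eqref{eq:gev}. The conditions \eqref{eq:N2} follow from $\cG=\cG_a=0$ at $t=0$.

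\medskip\noindent{\bf Step 4: the multipliers vanish.} We differentiate $\cG=0$ in $t$. By \eqref{eq:mass} we get $0=\av{\cR_i}=c\av1$. The constant term of $\av1$ is not zero, so $c=0$ and $\cR_i=0$. In the same way, $\cG_a=0$ and \eqref{eq:mom} give
$$
 0=\av{\cR_rP_a}=c^b\av{P_a\,\pa_b\log U}.
$$
The constant term of the last matrix is $\fm\sqrt\om\int\pa_aU\pa_bU$, which is invertible. Hence ${\bf c}=0$ and $\cR_r=0$.

\subsection{Uniqueness and patching}

\begin{lem}\label{l:uniq}
On the product of a time interval containing $0$ and of an open subset of a chart, at most one regular series satisfies $\cR_i=\cR_r=0$, \eqref{eq:N1} and \eqref{eq:N2}.
\end{lem}

\begin{pf}
By Lemma \ref{l:cons} and \eqref{eq:N2}, any such series satisfies $\cG=\cG_a=0$. Suppose that two of them agree up to order $j-1$, and let $W$ be the difference of their coefficients $(\varphi_j,Y_j)$. The operators $\e$, $\e\z^a$ and $\e\pa_*$ raise the order. Hence the difference at order $j$ solves \eqref{eq:lin} with zero multipliers and with the following right-hand sides. The functions $f_i,f_r$ are linear in $(W,\pa_sW)$. The functions $G,G_a$ consist of terms linear in $(W,\pa_sW)$, and of $I$ and $I\pa_l$ applied to terms linear in the order $j$ difference. Solving as in Step 2, we find
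$$
 \pa_tW=\ell_1(W,\pa_sW)+I\ell_2(\pa_tW,W,\pa_sW)+I\pa_l\,\ell_3^l(\pa_tW,W,\pa_sW),\qquad W|_{t=0}=0,
$$
where the $\ell$'s are linear, with analytic coefficients. If $W=O(t^q)$ with $q\ge1$, this equation gives $W=O(t^{q+1})$. Since $W$ is analytic, it vanishes. By \eqref{eq:N1}, the differences of $\alpha_j$ and of $\beta_j$ then vanish too.
\end{pf}

\begin{pfn} {\sc of Proposition \ref{p:formal}}.
We cover $\Sigma$ by finitely many of the sets $\{|s|<r_0/8\}$ of Subsection \ref{ss:contr}. By Lemma \ref{l:uniq} the local solutions agree on the overlaps, so they define a global one. Next, the substitution $(\e,\z,\beta)\mapsto(-\e,-\z,-\beta)$ leaves $y$, $A$, $B$ and $Q$ unchanged, and it changes the sign of $P$ and of $\D$. It therefore preserves $\cR_r$, changes the sign of $\cR_i$, and preserves \eqref{eq:N1} and \eqref{eq:N2}. By uniqueness $\varphi$ and $Y$ are even in $\e$, so $\varphi_1=0$ and $Y_1=0$.
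\end{pfn}

\subsection{Truncation}

\begin{pro}\label{p:approx}
There exist $c_1,C>0$ such that for every small admissible $\e$ there is a function $\Psi_\e$ on $[-T_1,T_1]\times M$ which satisfies, uniformly in $t$,
\begin{equation}\label{eq:err}
 \|\cS_\e(\Psi_\e)\|_{L^2}\le Ce^{-c_1/\e},\qquad\quad
 \|\Psi_\e-\Psi_\e^0\|_\e+\|\Psi_\e-\Psi^0_\e\|_{L^\infty}\le C\e .
\end{equation}
Moreover $\e\pa_t\Psi_\e$ and $(\e\n)^q\Psi_\e$, for $0\le q\le m$, are bounded in $L^2\cap L^\infty$.
\end{pro}

\begin{pf}
Let $N=[\varsigma/\e]$, where $\varsigma$ is a small constant. We truncate the series of Proposition \ref{p:formal} after the order $N$, and we denote the resulting polynomials by the same letters. For the moment we evaluate them at a complex number $z$, in place of $\e$, with $|z|\le e\,\e$. For $r\le N$ and $1\le j\le N$ we have
$$
 \big(C_1|z|(j+r)\big)^j\le C_1|z|(j+r)\,(2eC_1\varsigma)^{j-1}.
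$$
If $\varsigma$ is small, summing \eqref{eq:gev} we obtain
\begin{equation}\label{eq:sum}
 |\pa^\gamma\varphi|+|\pa^\gamma Y|\le C\e^2,\qquad\quad
 [\pa^\gamma\n\alpha]_{m+1,\z}+\frac{|\pa^\gamma\alpha|}{1+r}\le C\e(1+r)\le C\varsigma ,
\end{equation}
and the same for $\beta$. For the first inequality we used that $\varphi_1=Y_1=0$. In particular, for $\varsigma$ small, $|\alpha|\le\frac14(1+r)$ and $|Y+z\lambda\z|<r_0/2$. It follows that $e^{(p-1)A}$ is bounded, and so are $P$, $Q$ and their $\D$-derivatives up to order $m$.

Fix $(t,s,\z)$ with $r\le N$. Then $\cR_i$ and $\cR_r$ are holomorphic functions of $z$ in the disc of radius $e\,\e$, with a bound independent of $\e$. They vanish at $z=0$ to order $N+1$, because the truncated series agrees with the formal solution up to order $N$. By the Schwarz lemma,
\begin{equation}\label{eq:schw}
 |\cR_i|+|\cR_r|\le Ce^{-N}\qquad\quad\hbox{for } z=\e,\ \ r\le N .
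\end{equation}

We now define $\Psi_\e$ by \eqref{eq:ans}, multiplied by a cutoff function of $r/N$ which equals $1$ on $[0,\frac12]$ and vanishes outside $[0,1)$. It is globally defined, because $\e$ is admissible and its support lies within distance $C\varsigma$ of $K_t$. By the above bounds,
$$
 |\e\pa_t\Psi_\e|+|(\e\n)^q\Psi_\e|\le Ce^{-3r/4},\qquad\quad 0\le q\le m .
$$
For $r\le N/2$, \eqref{eq:res} and \eqref{eq:schw} give $|\cS_\e(\Psi_\e)|\le Ce^{-N}$. For $r\ge N/2$, each term of $\cS_\e(\Psi_\e)$ is $O(e^{-3N/8})$. This proves the first estimate in \eqref{eq:err}.

Finally, by \eqref{eq:sum}, for $r\le N/2$ we have $\z=\sqrt\om\,y/\e+O(\e)$ and
$$
 |e^{\alpha+i\beta+i\varphi/\e}-1|\le C\e(1+r)^2e^{r/4},
$$
with a similar bound for $\e$ times the gradient. For $r\ge N/2$, both $\Psi_\e$ and $\Psi^0_\e$ are $O(e^{-3r/4})$, together with $\e$ times their gradients. Hence $|\Psi_\e-\Psi^0_\e|+\e|\n(\Psi_\e-\Psi^0_\e)|\le C\e e^{-r/2}$, which gives the second estimate in \eqref{eq:err}.
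\end{pf}

\section{Proof of Theorem \ref{t:main}}\label{s:pf}

Let $\psi_\e$ be the solution of \eqref{eq:nls} with $\psi_\e(0)=\Psi_\e(0)$. We put $\phi=\psi_\e-\Psi_\e$ and $f(z)=|z|^{p-1}z$. By Proposition \ref{p:approx}, it suffices to find $T,c_2>0$ such that $\psi_\e$ exists on $[-T,T]$ and satisfies there
\begin{equation}\label{eq:goal}
 \|\phi\|_{H^1}+\|\phi\|_{L^{p+1}}\le Ce^{-c_2/\e},
\end{equation}
with the same bound in $L^\infty$ in cases (i) and (ii). For the local Cauchy theory and the Strichartz estimates we refer to \cite{caz}.

\medskip\noindent{\bf Cases (i) and (ii).} In case (ii) the function $f$ is of class $C^m$, and $m>n/2$. Thus there is a local solution in $H^m$, which can be continued as long as it stays bounded. In case (i) we have $m=2$. We then replace $f$ by a globally Lipschitz function which agrees with it for $|z|\le\sup|\Psi_\e|+2$, so that a global $L^2$ solution exists.

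In both cases, as long as $\|\phi\|_{L^\infty}\le1$, we have $\e\big|\frac d{dt}\|\phi\|_{L^2}\big|\le C\|\phi\|_{L^2}+\|\cS_\e(\Psi_\e)\|_{L^2}$. Hence
\begin{equation}\label{eq:L2}
 \|\phi(t)\|_{L^2}\le Ce^{(C|t|-c_1)/\e}.
\end{equation}
On the same time interval we also have
\begin{equation}\label{eq:Hm}
 \|\psi_\e(t)\|_{H^m}\le C\e^{-m}e^{C|t|/\e}.
\end{equation}
In case (ii) this follows from Moser's inequality $\|f(\psi_\e)\|_{H^m}\le C\|\psi_\e\|_{H^m}$, valid for bounded functions, and from Gronwall's lemma. In case (i), the $L^2$ estimate for the difference of $\psi_\e$ and of its time translates gives $\|\e\pa_t\psi_\e\|_{L^2}\le Ce^{C|t|/\e}$. Then \eqref{eq:Hm} follows from the equation.

Interpolating between \eqref{eq:L2} and \eqref{eq:Hm} by the Gagliardo--Nirenberg inequalities, we find $c'>0$ such that
$$
 \|\phi(t)\|_{L^\infty}+\|\phi(t)\|_{H^1}\le C\e^{-m}e^{(C|t|-c')/\e}.
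$$
We take $T\le T_1$ with $CT\le c'/2$. For small $\e$, a continuity argument shows that $\|\phi\|_{L^\infty}<1$ on $[-T,T]$. Thus $\psi_\e$ solves the original equation on this interval, and \eqref{eq:goal} holds.

\medskip\noindent{\bf Case (iii).} We divide $t$ and $x$ by $\e$. This changes the norms only by powers of $\e$, which we absorb by decreasing $c_1$. The local solution exists as long as its $H^1$ norm stays bounded. It conserves the energy
$$
 E(\psi)=\int\tfrac12|\n\psi|^2+\tfrac12V|\psi|^2-\tfrac1{p+1}|\psi|^{p+1},
$$
and it keeps the $H^2$ regularity of the initial datum.

Suppose that $\|\phi\|_{H^1}\le1$. Since $\Psi_\e$ is bounded, we have $|f(\Psi_\e+\phi)-f(\Psi_\e)|\le C(|\phi|+|\phi|^p)$. Let $(q,p+1)$ be a Strichartz admissible pair, so that $q>2$. On a time interval of length $\tau$, the Sobolev embedding gives
$$
 \big\||\phi|^p\big\|_{L^{q'}L^{(p+1)/p}}\le C\tau^{1-\frac2q}\|\phi\|_{L^qL^{p+1}} .
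$$
Applying the Strichartz estimates on consecutive intervals of small fixed length, we get $\|\phi(t)\|_{L^2}\le Ce^{C|t|-c_1/\e}$. This is exponentially small for $|t|\le T/\e$, if $T$ is small. By interpolation, so is $\|\phi\|_{L^{p+1}}$.

Next, $|\frac d{dt}E(\Psi_\e)|\le\|\cS_\e(\Psi_\e)\|_{L^2}\|\pa_t\Psi_\e\|_{L^2}$. Therefore $E(\Psi_\e+\phi)-E(\Psi_\e)$ is exponentially small too. On the other hand,
$$
 \tfrac12\|\n\phi\|_{L^2}^2\le E(\Psi_\e+\phi)-E(\Psi_\e)+\|E'(\Psi_\e)\|_{L^2}\|\phi\|_{L^2}
 +C\|\phi\|_{L^2}^2+C\|\phi\|_{L^{p+1}}^{p+1},
$$
and $\|E'(\Psi_\e)\|_{L^2}$ is bounded by a power of $1/\e$. Hence $\|\phi\|_{H^1}$ is exponentially small, and \eqref{eq:goal} follows by continuity.

\medskip

In the whole argument, the constants depend on $(X,\om)$ only through the size of the complex neighbourhoods, the bounds on the holomorphic extensions, and the radius of a tubular neighbourhood of $K_t$. They are therefore uniform in compact analytic families, and the proof of Theorem \ref{t:main} is complete. \rule{2mm}{2mm}

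\medskip

\begin{pfn} {\sc of Corollary \ref{c:cauchy}}.
Since $\theta\ne1$, the second equation in \eqref{eq:law} expresses $\om$ as an analytic function of $s$, $X$ and $\pa_sX$. The first equation then has the form $\ddot X=F(s,X,\dot X,\pa_sX,\pa_s^2X)$, with $F$ analytic. By the Cauchy--Kowalevski theorem and the compactness of $\Sigma$, it has a unique analytic solution for small $|t|$, which depends analytically on parameters.

Let $h_1,\dots,h_b$ be harmonic, hence analytic, one-forms on $K_0$ representing a basis of the integral cohomology classes. We change the tangential part of the initial velocity so as to add $\sum\mathfrak a_qh_q$ to $\frac12\dot X\cdot dX$. This gives an analytic family of irrotational solutions, with parameter $\mathfrak a\in\R^b$. Each small $\e$ is admissible for some $\mathfrak a$ with $|\mathfrak a_q|\le2\pi\e$. We apply Theorem \ref{t:main} to this member of the family. It differs by $O(\e)$ from $(X,\om)$ in $C^1$, so the two limits follow from \eqref{eq:prof}.
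\end{pfn}

\section{Proofs of Theorem \ref{t:conv} and Corollary \ref{c:sharp}}\label{s:conv}

\begin{pfn} {\sc of Theorem \ref{t:conv}}.
Put $\rho=|\psi_\e|^2$ and ${\bf j}=\e\,\Im(\overline\psi_\e\n\psi_\e)$. Solutions of \eqref{eq:nls} satisfy $\pa_t\rho+2\,{\rm div}\,{\bf j}=0$. Moreover, for every smooth vector field $\Xi$ with compact support,
\begin{equation}\label{eq:vir}
 \frac d{dt}\int{\bf j}\cdot\Xi=\int2\e^2\,\Re\big(\n_{\n\psi_\e}\Xi\cdot\n\overline\psi_\e\big)
 -\frac{p-1}{p+1}|\psi_\e|^{p+1}{\rm div}\,\Xi-\rho\,\Xi\cdot\n V-\frac{\e^2}2\rho\,\Delta_g{\rm div}\,\Xi .
\end{equation}
Let $\nu_t=C_0\om^{\theta-1}d\sigma_t$, and let $\Pi^\perp$ be the projection onto the normal space of $K_t$. By our assumption, in computing the limits of these quantities we can replace $\psi_\e$ by $\Psi^0_\e$. Using \eqref{eq:poh} we find, after division by $\e^d$,
$$
 \rho\rightharpoonup\nu_t,\qquad {\bf j}\rightharpoonup\n\Theta\,\nu_t,\qquad
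 \frac{p-1}{p+1}|\psi_\e|^{p+1}\rightharpoonup\frac\om\theta\,\nu_t,
$$
$$
 2\e^2\,\Re(\n\psi_\e\otimes\n\overline\psi_\e)\rightharpoonup\Big(2\n\Theta\otimes\n\Theta+\frac\om\theta\,\Pi^\perp\Big)\nu_t .
$$
The mass law becomes $\pa_t\nu_t+{\rm div}(2\n\Theta\,\nu_t)=0$. Since $\n\Theta$ is smooth, $\nu_t$ is the image of $\nu_0$ under the flow of $2\n\Theta$. Hence this flow maps $K_0$ onto $K_t$, and the second equation in \eqref{eq:law} holds.

The limit of \eqref{eq:vir} is
$$
 \frac d{dt}\int\n\Theta\cdot\Xi\,d\nu_t=\int\Big(2\n_{\n\Theta}\Xi\cdot\n\Theta-\frac\om\theta\,{\rm div}_{K_t}\Xi-\Xi\cdot\n V\Big)d\nu_t .
$$
Since $\nu_t$ is transported by the flow, the left-hand side equals $\int(\frac12D_t\dot X\cdot\Xi+2\n_{\n\Theta}\Xi\cdot\n\Theta)\,d\nu_t$. By the divergence theorem on $K_t$,
$$
 -\int\frac\om\theta\,{\rm div}_{K_t}\Xi\,d\nu_t=\int\Big(\n^\top\om+\frac\om\theta{\bf H}\Big)\cdot\Xi\,d\nu_t .
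$$
Since $\Xi$ is arbitrary, we obtain the first equation in \eqref{eq:law}.
\end{pfn}

\begin{pfn} {\sc of Corollary \ref{c:sharp}}.
By Theorem \ref{t:conv} we have a smooth solution of \eqref{eq:law} on $[0,T]$ with $\dot X=0$ at $t=0$. We parametrize $K_0$ so that $\om^{\theta-1}|X_s|=1$ at $t=0$, and hence at all times. Then \eqref{eq:law} reads
$$
 \frac12X_{tt}=\frac1\theta\,\pa_s\Big(\frac{\om^\theta}{|X_s|}\,X_s\Big).
$$
The components of $X$ orthogonal to $K_0$ solve a linear wave equation with zero data, so they vanish. The remaining component $x$ has $x_s>0$ and solves
$$
 x_{tt}+\frac2{\theta-1}\,x_s^{-\frac{2\theta-1}{\theta-1}}\,x_{ss}=0 .
$$
This equation is elliptic, because $\theta>1$. Since $x_t(0,\cdot)=0$, the even extension of $x$ in $t$ is a solution of class $C^{2,1}$ across $t=0$. Solutions of class $C^{2,1}$ of analytic elliptic equations are analytic \cite{mor}. Therefore $x(0,\cdot)$ is analytic, and $\om(0,\cdot)=x_s^{-1/(\theta-1)}$ is an analytic function of the arc length $x$.
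\end{pfn}

\end{document}
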